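\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\def\NN{\mathbb{N}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\Gm{\mathbb{G}_m}
\def\cD{\mathcal{D}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}\def\cC{\mathcal{C}}
\def\bfO{\mathbf{O}}\def\bfB{\mathbf{B}}\def\fo{\mathfrak{o}}
\def\la{\lambda}\def\La{\Lambda}\def\al{\alpha}\def\si{\sigma}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cox}{Cox}
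\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}

\title{Peter--Weyl models of spherical varieties over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every complex affine spherical variety has a distinguished model over $\ZZ$ whose coordinate ring has a multiplicity-free filtration by dual Weyl modules. No prime has to be inverted. All fibres are spherical with the same weight monoid, and over any discrete valuation ring the models with such a reduction are indexed by the lattice points of the valuation cone. The construction rests on an integral form of the Cox ring of a wonderful variety. In the spherically closed case we prove that this form is a universal deformation over arbitrary base rings.
\end{abstract}
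\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
A split reductive group $G$ has a preferred model over $\ZZ$, and this model retains a form of the Peter--Weyl theorem: its coordinate ring is filtered by dual Weyl modules for $G\times G$, one for each dominant weight. Lusztig's canonical bases \cite{Lus} make the filtration explicit. Starting from it, Chi and Jacques \cite{CJ} obtain finitely generated normal models of reductive monoids. Bao and Song \cite{BS1,BS2} have parallel results for symmetric spaces and their affine embeddings.

All of these are \emph{affine spherical varieties}, that is, normal affine varieties whose coordinate ring is multiplicity free. One would like to know whether every affine spherical variety has such a model. There are two difficulties. No theory of canonical bases is available in this generality. Moreover, homogeneous spaces over $\ZZ$ do not give the answer: in characteristic $2$ the quotient $\mathrm{SL}_2/N(T)$ is an affine plane, and it has more highest weights than in characteristic $0$. The goal of this paper is to construct the models, for all affine spherical varieties and at all primes.

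\subsection{Main results}
Let $G$ be a split reductive group over $\ZZ$ with Borel subgroup $B=TU$. Let $\nabla(\la)$ be the dual Weyl module over $\ZZ$ of highest weight $\la$. For an affine spherical variety, the \emph{weight monoid} $\Gamma$ is the set of weights of its $U$-invariant functions. The \emph{valuation cone} $\cV\subset\Hom(\ZZ\Gamma,\QQ)$ is the set of its $G$-invariant valuations, restricted to $B$-eigenfunctions.

\begin{theo}[see \S\ref{sec:models}]\label{theo:main}
Let $X$ be an affine spherical $G_\CC$-variety with weight monoid $\Gamma$ and valuation cone $\cV$. There is a finitely generated $G$-stable $\ZZ$-form $\bfO$ of the algebra $\CC[X]$ with the following properties.
\begin{enumerate}
\item The $G$-module $\bfO$ has a filtration whose quotients are the $\nabla(\la)$, $\la\in\Gamma$, each occurring once. There are elements $f_\la\in\bfO$ with $f_\la f_\mu=f_{\la+\mu}$ such that $(\bfO\otimes R)^U=\bigoplus_{\la\in\Gamma}Rf_\la$ for every ring $R$.
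\item For every algebraically closed field $k$, the scheme $\Spec(\bfO\otimes k)$ is a spherical variety with weight monoid $\Gamma$. It is strongly $F$-regular if $k$ has positive characteristic.
\item Let $\fo$ be any discrete valuation ring, with uniformizer $\pi$ and fraction field $K$. Call a finitely generated $G$-stable $\fo$-subalgebra $E\subset\bfO\otimes K$ a \emph{good model} if $E[1/\pi]=\bfO\otimes K$ and the geometric special fibre of $\Spec E$ is a spherical variety with weight monoid $\Gamma$. For each $w\in\cV\cap\Hom(\ZZ\Gamma,\ZZ)$ there is exactly one good model with
\[E^U=\bigoplus_{\la\in\Gamma}\pi^{-w(\la)}\fo f_\la,\]
and there are no other good models.
\end{enumerate}
\end{theo}

Parts (1) and (2) alone would allow the fibre at some prime to be a degeneration of $X$, for instance the horospherical one. Part (3) excludes this. For $\fo=\ZZ_{(p)}$ it places $\bfO$ at the apex of the cone of all good models, and this determines $\bfO$ from $\bfO\otimes\QQ$ (Corollary \ref{cor:unique}). For $\fo=k[[t]]$ it says that the degenerations of each fibre are governed by the same cone as over $\CC$. Projective spherical varieties are treated in Corollary \ref{cor:projective}.

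The rings $\bfO$ are cut out of a family that generalizes the Vinberg monoid. Let $W$ be a complex wonderful variety of an adjoint group, and let $\Sigma$ be its set of spherical roots. Its Cox ring $\Cox(W)$ is free over a polynomial ring $\CC[s_\si:\si\in\Sigma]$. The fibre at the origin is a multicone over a flag variety, so it has an evident integral form $A$. Deformations of $A$ are understood to be graded and equivariant (Definition \ref{def:deformation}).

\begin{theo}[Theorems \ref{theo:existence} and \ref{theo:universal}]\label{theo:cox}
There is a deformation $\cR$ of $A$ over $\ZZ[s_\si:\si\in\Sigma]$ such that $\cR\otimes\CC\cong\Cox(W)$, and such that the restriction of $\cR$ to each coordinate axis is nontrivial over every field. If $W$ is spherically closed, then $\cR$ is universal: every deformation of $A$ over an $\NN\Sigma$-graded ring is obtained from $\cR$ by a unique base change.
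\end{theo}

The main step is to compute the first order deformations of $A$ with coefficients in an arbitrary abelian group (Theorem \ref{theo:tangent}). They occur only in the degrees predicted by characteristic zero, apart from a group $\ZZ/2$ for each so-called loose spherical root. Vanishing with coefficients in $\CC/\ZZ$ then lets us put an integral structure on $\Cox(W)$, one degree at a time.

Our models are commutative; we do not construct quantizations or canonical bases. Also, a fibre need not be homogeneous when $X$ is. For $X=\mathrm{SL}_2/N(T)$ one obtains the complement of the conic $ac=b^2$ in the projective plane of symmetric matrices, and this has a fixed point in characteristic $2$.

\subsection{Related work}
The closest integral results are \cite{Lus,CJ} for groups and monoids and \cite{BS1,BS2} for symmetric spaces, whose fibres are identified there in characteristic different from $2$. De Concini and Springer \cite{DS} compactify symmetric spaces away from $2$. Tange \cite{Ta} studies Frobenius splittings and good filtrations for a class of spaces that contains these and is closed under parabolic induction. For an arbitrary spherical variety, Brion and Inamdar \cite{BI} prove Frobenius splitting at all sufficiently large primes.

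Over $\CC$, the deformation theory of horospherical varieties is due to Alexeev and Brion \cite{AB}. The complex case of the universal property in Theorem \ref{theo:cox} is a variant of a theorem of Cupit-Foutou \cite{CF}, and the complex tangent spaces are computed in general by Avdeev and Cupit-Foutou \cite{ACF}. The idea of studying a deformation at a point of the open orbit comes from these works. They rely on complete reducibility, which we have to do without. Our use of downward closed sets of weights in \S\ref{sec:models} follows \cite{CJ,BS2}, and the passage to the associated graded ring goes back to Popov \cite{Po} and Grosshans \cite{Gr}. We use Luna's axioms and the list of spherical roots, but not the classification of wonderful varieties.

\subsection{Organization of the article}
In \S\ref{sec:wonderful} we review wonderful varieties and introduce the algebra $A$. Its first order deformations are computed in \S\ref{sec:deformations}. In \S\ref{sec:cox} we construct the integral Cox ring and prove its universal property. In \S\ref{sec:models} we deduce Theorem \ref{theo:main}.

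\subsection{Notations and conventions}
Rings are commutative and unital, $\NN=\ZZ_{\ge0}$, and unadorned tensor products are over $\ZZ$. A $G$-module is a $\ZZ[G]$-comodule. Spherical varieties are normal. We write $\Delta$ for the set of simple roots and $B^-=TU^-$ for the opposite Borel subgroup. Dynkin diagrams are numbered as in Bourbaki. The height $\hgt(\mu)$ of a weight is its pairing with the sum of the positive coroots. We fix a Chevalley basis $(e_\gamma)$ and write $F_\beta^{(q)}$, for $\beta\in\Delta$, for the divided powers of $e_{-\beta}$. These generate the distribution algebra of $U^-$ over $\ZZ$ \cite[II.1.12]{Ja}.

\section{Wonderful varieties and horospherical algebras}\label{sec:wonderful}
Until the end of \S\ref{sec:cox}, the group $G$ is semisimple and simply connected, and $W$ is a wonderful $G_\CC$-variety on which the centre acts trivially.

\subsection{Review of colors and spherical roots}
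The following facts go back to Luna \cite{Lu}; see \cite[\S\S1.1, 1.2]{BL}, \cite[\S2]{Br} and \cite[\S2]{CF}. The set $\cD$ of colors is a basis of $\La=\Pic(W)$. Let $(\rho_D)_{D\in\cD}$ be the dual basis and let $\La^+=\NN\cD$. Restriction to the closed orbit gives a homomorphism $\omega\colon\La\to X^*(T)$. We write $\pair{\la}{\al}$, $\hgt(\la)$ and $\nabla(\la)$ for the objects attached to $\omega(\la)$.

The classes of the $G$-stable prime divisors form the set $\Sigma\subset\La$ of \emph{spherical roots}. Their images under $\omega$ are linearly independent elements of $\NN\Delta$, and we identify $\ZZ\Sigma$ with its image.
\begin{itemize}
\item[(W1)] For $\al\in\Delta$, the linear form $\pair{\cdot}{\al}$ on $\La$ equals $\rho_D+\rho_{D'}$ with $D\ne D'$ if $\al\in\Sigma$ (type $a$), and equals $2\rho_D$ if $2\al\in\Sigma$ (type $2a$). Otherwise it equals $\rho_D$ (type $b$) or $0$. We say that $\al$ \emph{moves} the colors that appear.
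\item[(W2)] Each color is moved by some simple root, and all roots moving it have the same type. If two distinct roots $\al,\al'$ move a color that is not of type $a$, then they are orthogonal, of type $b$, and $\al+\al'\in\Sigma$.
\item[(W3)] If $D$ is of type $a$ and $\si\in\Sigma\setminus\Delta$, then $\rho_D(\si)\le0$.
\item[(W4)] A spherical root is a simple root, or $\al_1+\dots+\al_n$ with support $A_n$ ($n\ge2$), or $\al_1+\al_2$ with support $G_2$, or one of the weights $\si$ in the following table.
\end{itemize}
\[
\begin{array}{r|l|l|l|c}
&\text{support}&\si&I&\rho_D(\si)\\ \hline
1&A_1&2\al_1&\al_1&2\\
2&A_1\times A_1&\al_1+\al_1'&\al_1,\al_1'&2\\
3&B_n,\ n\ge2&2\al_1+\dots+2\al_n&\al_1&2\\
4&B_3&\al_1+2\al_2+3\al_3&\al_3&2\\
5&D_n,\ n\ge3&2\al_1+\dots+2\al_{n-2}+\al_{n-1}+\al_n&\al_1&2\\
6&G_2&4\al_1+2\al_2&\al_1&2\\
7&C_n,\ n\ge3&\al_1+2\al_2+\dots+2\al_{n-1}+\al_n&\al_2&1\\
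8&F_4&\al_1+2\al_2+3\al_3+2\al_4&\al_4&1\\
9&B_n,\ n\ge2&\al_1+\dots+\al_n&\al_1&1\\
10&G_2&2\al_1+\al_2&\al_1&1
\end{array}
\]
The last two columns are explained by the next lemma. Let $\Pi$ be the set of simple roots that move no color. It is orthogonal to $\ZZ\Sigma$, and in particular to all simple roots of type $a$ or $2a$. For a color $D$, let $\Delta_D$ be the set of simple roots that move no color other than $D$. If $D$ is of type $a$, then $\Delta_D=\Pi$.

\begin{lem}\label{lem:table}
Let $D$ be of type $b$ or $2a$, and let $I$ be the set of roots moving it, so that $\Delta_D=\Pi\cup I$. At most one spherical root $\si_D$ is supported in $\Delta_D$. If it exists, its support is the union of the components of $\Delta_D$ that meet $I$, and $(\si_D,I,\rho_D(\si_D))$ is given by a row of the table.
\end{lem}
\begin{proof}
An element $\si\in\ZZ\Sigma$ supported in $\Delta_D$ is determined by its pairings with the coroots of $\Delta_D$, hence by $\rho_D(\si)$. This gives uniqueness. The support is as stated because the inverse of an irreducible Cartan matrix has positive entries. If $|I|\ge2$, we are in row 2 by (W2). If $I=\{\al\}$, then $\si_D\ne\al$ and $\si_D$ is orthogonal to all roots in its support except $\al$. We conclude by (W4).
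\end{proof}

\begin{defi}
A spherical root is \emph{loose} if it is of the form $\si_D$ and belongs to row 9 or 10. We put $\bar\si=2\si$ if $\si$ is loose and $\bar\si=\si$ otherwise. The variety $W$ is \emph{spherically closed} if it has no loose root.
\end{defi}

\subsection{The horospherical algebra}\label{subsec:A}
We have $\nabla(\mu)=\Ind_{B^-}^G\ZZ_\mu$, which is zero unless $\mu$ is dominant. Let $x\colon\nabla(\mu)\to\ZZ_\mu$ be the evaluation map. For dominant $\mu$, let $f_\mu$ be the highest weight vector with $x(f_\mu)=1$; then $(\nabla(\mu)\otimes J)^U=f_\mu\otimes J$ for every abelian group $J$. For any weight $\mu$ and any $G$-module $E$, Frobenius reciprocity and Kempf's vanishing theorem \cite[I.3.4, II.4.5, II.8.8]{Ja} show that composition with $x$ is a bijection
\begin{equation}\label{eq:frob}
\Hom_G(E,\nabla(\mu)\otimes J)\cong\Hom_{B^-}(E,\ZZ_\mu\otimes J).
\end{equation}

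For a submonoid $\Gamma\subset\La^+$ we form the graded ring $A(\Gamma)=\bigoplus_{\la\in\Gamma}\nabla(\la)$, and we put $A=A(\La^+)$. The map $x\colon A\to\ZZ$ is a $U^-$-invariant ring homomorphism. We need two standard facts.
\begin{itemize}
\item[(A1)] The products $\nabla(\la)\otimes\nabla(\mu)\to\nabla(\la+\mu)$ are surjective for $\la,\mu\in\La^+$. The kernel of $\Sym(\bigoplus_D\nabla(D))\to A$ is generated in the degrees $D+D'$. Over fields this is proved in \cite{KR} and \cite[\S3.5]{BK}, and the integral statement follows by Nakayama's lemma.
\item[(A2)] Let $\cD'\subset\cD$. Let $P'\supset B^-$ be the parabolic subgroup attached to the simple roots that move no color in $\cD'$. Inverting the $f_D$, $D\in\cD'$, turns $A(\NN\cD')$ into the ring of Laurent polynomials in these elements over the coordinate ring of the big cell of $G/P'$.
\end{itemize}

\subsection{The Cox ring}
Let $\Cox(W)=\bigoplus_{\la\in\La}H^0(W,\mathcal{O}(\la))$. It contains the canonical sections $f_D$ of the colors and the $G$-invariant canonical sections $s_\si$ of the boundary divisors. By \cite[\S3]{Br}, it is a factorial ring, free over the polynomial ring $\CC[s]=\CC[s_\si:\si\in\Sigma]$. Its $U$-invariants form the polynomial ring on the $f_D$ and $s_\si$. Restriction to the closed orbit identifies $\Cox(W)/(s_\si:\si\in\Sigma)$ with $A\otimes\CC$. We are free to rescale the $s_\si$.

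\begin{lem}\label{lem:complex}
For $\si\in\Sigma$, the graded $\CC[s_\si]$-algebra $\cS=\Cox(W)/(s_\tau:\tau\ne\si)$ is not equivariantly isomorphic to $A\otimes\CC[s_\si]$.
\end{lem}
\begin{proof}
Let $W_\si\subset W$ be the wonderful subvariety of rank one defined by the $s_\tau$, $\tau\ne\si$. Looking at highest weight vectors, we see that $\cS$ embeds in the ring of sections over $W_\si$. So $W_\si=\Proj\bigoplus_n\cS_{n\la}$ for ample $\la$. An isomorphism as in the statement would give an action of $\Gm$ on $\cS$ that commutes with $G$, scales $s_\si$ and fixes the $f_D$. It would move the rational function $s_\si\prod_Df_D^{-\rho_D(\si)}$ on $W_\si$. But a wonderful variety has only finitely many equivariant automorphisms \cite[\S2.1]{Br}.
\end{proof}

\section{Equivariant deformations over the integers}\label{sec:deformations}
In this section $\xi$ is a nonzero element of $\NN\Sigma$ and $J$ is an abelian group.

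\subsection{Review of basic definitions}
Regard $A\otimes J$ as a graded $A$-module with $J$ placed in degree $\xi$. Let $T^0_\xi(J)$ be the group of graded equivariant derivations $A\to A\otimes J$. Let $T^1_\xi(J)$ be the group of classes of square-zero extensions
\[0\to A\otimes J\to E\to A\to0\]
of $\La$-graded rings with $G$-action. Both are additive functors of $J$. Since $A$ is flat over $\ZZ$, an exact sequence $0\to J'\to J\to J''\to0$ gives the usual exact sequence
\begin{equation}\label{eq:six}
0\to T^0_\xi(J')\to T^0_\xi(J)\to T^0_\xi(J'')\to T^1_\xi(J')\to T^1_\xi(J)\to T^1_\xi(J'').
\end{equation}

\begin{lem}\label{lem:fg}
Every class in $T^1_\xi(J)$ comes from a finitely generated subgroup of $J$.
\end{lem}
\begin{proof}
Given an extension $E$, choose a finitely generated graded $G$-stable subring $E'$ that maps onto $A$. The kernel of $E'\to A$ is a finitely generated ideal, so it lies in $A\otimes J'$ with $J'$ finitely generated. Then $E$ is induced by the extension $E'+A\otimes J'$.
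\end{proof}

\begin{defi}\label{def:deformation}
Let $S=S_0\oplus S_+$ be an $\NN\Sigma$-graded ring. A \emph{deformation} of $A$ over $S$ is a $\La$-graded $S$-algebra $E$ with $G$-action, free as a graded $S$-module, together with a graded equivariant isomorphism of $S_0$-algebras $E/S_+E\cong A\otimes S_0$.
\end{defi}

Any homogeneous lift of a homogeneous basis of $A$ is an $S$-basis of $E$. In particular, $E_\la$ involves only the finitely many $S_\eta$ with $\hgt(\eta)\le\hgt(\la)$. So deformations and their isomorphisms can be built one degree of $S$ at a time.

\begin{lem}\label{lem:lifting}
Let $S'\to S$ be a graded surjection whose kernel $J$ is concentrated in degree $\xi$. Let $E$ be a deformation over $S$. If $E$ lifts to $S'$, then the isomorphism classes of its liftings form a torsor under $T^1_\xi(J)$, compatibly with base change. The automorphism group of a lifting is $T^0_\xi(J)$.
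\end{lem}
\begin{proof}
The standard argument respects gradings and $G$-actions; we recall it. For liftings $E',E''$, the quotient $N$ of $E'\times_EE''$ by the diagonal copy of $A\otimes J$ is an extension of the $S$-algebra $E$ by $A\otimes J$. Its splittings are the isomorphisms $E'\cong E''$. As $E$ is flat over $S$, the extension $N$ is pulled back from the extension $N/S_+N$ of $A\otimes S_0$. Restricting the latter to $A$ gives the difference class. Conversely, an extension of $A$ gives an extension of $A\otimes S_0$ by $A\otimes J$, which we pull back to $E$ and add to $E''$ by Baer sum.
\end{proof}

\subsection{Generators and relations}
Put $|\xi|=\sum_D\max(\rho_D(\xi),0)$. We have $|\xi|\ge1$, since $\xi$ pairs positively with some simple coroot.

\begin{lem}\label{lem:quadratic}
If $|\xi|\ge3$, then $T^1_\xi(J)=0$. If $\xi=\si_D$ is in row 1 or 2, then $T^1_\xi(J)$ embeds in $J$.
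\end{lem}
\begin{proof}
In both cases $|\xi|\ge2$, so $D-\xi\notin\La^+$ for every color $D$. Hence the generators $\nabla(D)$ lift uniquely to any extension $E$. By (A1), the class of $E$ is determined by the induced $G$-maps from the relations of degree $D+D'$ to $A_{D+D'-\xi}\otimes J$. If $|\xi|\ge3$, all the targets vanish.

In rows 1 and 2, only the relations $Q=\ker(\Sym^2\nabla(D)\to\nabla(2D))$ can contribute. By \eqref{eq:frob}, the map on $Q$ is determined by a map to $J$ from the weight space of $Q$ of weight $2\omega(D)-\xi$. This weight has multiplicity $2$ in $\Sym^2\nabla(D)$ and $1$ in $\nabla(2D)$, by (W1) and the representation theory of $\mathrm{SL}_2$. So the weight space is isomorphic to $\ZZ$.
\end{proof}

\subsection{Restriction to the base point}
Fix a color $D$ with $\rho_D(\xi)>0$, \emph{of type $a$ if there is one}. Put $A^D=A(\NN(\cD\setminus\{D\}))$. Let $\Phi_D$ be the set of positive roots supported in $\Delta_D$ but not in $\Pi$.

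In a $\La$-graded $G$-module, we say that the elements of degree $\la$ and weight $\omega(\la)-\eta$ have \emph{depth} $\eta$. An additive map to $J$ has depth $\eta$ if it kills all other depths. A \emph{derivation at $x$} is an additive map $\delta$ with $\delta(ab)=x(a)\delta(b)+x(b)\delta(a)$. As $x$ is $U^-$-invariant, $\delta\circ F_\beta^{(q)}$ is then also a derivation at $x$.

Let $V$ be the group of derivations $A\to\ZZ$ at $x$ that vanish on $A^D$. By (A2), the morphism $\Spec A\to\Spec A^D$ is smooth along $x$, and $V$ is its relative tangent space. Thus the part $V_\eta$ of depth $\eta$ is free of rank one for $\eta\in\Phi_D\cup\{0\}$ and is zero otherwise. For $\gamma\in\Phi_D$ a generator is $x\circ e_\gamma$. If also $\gamma-\beta\in\Phi_D$, then
\begin{equation}\label{eq:chev}
(x\circ e_\gamma)\circ F_\beta^{(1)}=x\circ[e_\gamma,e_{-\beta}]=\pm(r+1)\,x\circ e_{\gamma-\beta},
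\end{equation}
where $r$ is maximal such that $\gamma+r\beta$ is a root. Consider the map
\[c_\xi\colon V_\xi\otimes J\longrightarrow\bigoplus_{\beta\in\Delta,\ q\ge1}V_{\xi-q\beta}\otimes J,\qquad\delta\longmapsto(\delta\circ F_\beta^{(q)})_{\beta,q}.\]

\begin{prop}\label{prop:basepoint}
There are natural injections $T^0_\xi(J)\to\ker c_\xi$ and $T^1_\xi(J)\to\coker c_\xi$. The first is bijective if $D-\xi\in\La^+$.
\end{prop}
\begin{proof}
The module $A\otimes J$ vanishes in the degrees of $A^D$. Hence elements of $T^0_\xi(J)$ kill $A^D$, and $A^D$ lifts uniquely to any extension. Put $\hat A=\bigoplus_{\la\in\La}\nabla(\la)\supset A$. By \eqref{eq:frob}, composition with $x$ identifies $\ker c_\xi$ with the group of graded equivariant derivations $A\to\hat A\otimes J$ that kill $A^D$. Since $A^D$ and $\nabla(D)$ generate $A$, both assertions on $T^0_\xi$ follow.

Let $E$ be an extension. Call a derivation $\delta\colon E\to J$ at $x$ \emph{admissible} if it has depth $\xi$, kills $A^D$, and equals $x\otimes1$ on $A\otimes J$. Such a derivation exists. Indeed, by smoothness the extension $E/(\ker x\otimes J)$ of $A$ by $J$ splits over $A^D$ after inverting all $f_{D'}$, and we take the part of depth $\xi$ of the resulting retraction onto $J$. Two admissible derivations differ by an element of $V_\xi\otimes J$. Each $\delta\circ F_\beta^{(q)}$ kills $A\otimes J$ and $A^D$, so it lies in $V_{\xi-q\beta}\otimes J$. This defines the map to $\coker c_\xi$. It is natural in $J$, hence additive.

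Suppose that $E$ maps to zero. Then some admissible $\delta$ is $U^-$-invariant. By \eqref{eq:frob}, it comes from a graded equivariant derivation $\tilde\delta\colon E\to\hat A\otimes J$ that kills $A^D$ and is the identity on $A\otimes J$. The ring $E$ is generated by $A^D$, $A\otimes J$ and $E_D$. So $\tilde\delta$ splits the extension unless
\[\tilde\delta(E_D)\ne0\quad\text{and}\quad D-\xi\notin\La^+.\]
Assume that both conditions hold. Then $\omega(D-\xi)$ is dominant, and $\rho_{D'}(D-\xi)<0$ for some color $D'$, possibly equal to $D$. By (W1), $D'$ is of type $a$. As $\rho_{D'}(\xi)>0$, our color $D$ is of type $a$ too.

Let $\cD'=\cD\setminus\{D,D'\}$. The $A(\NN\cD')$-module $N=\bigoplus_{\mu\in\NN\cD'}\nabla(D+\mu)$ lifts uniquely to $E$, and it contains $E_D$. The restriction of $\delta$ to $N$ factors through the fibre of $N$ at $x$. With $P'$ as in (A2), this fibre is $\Ind_{B^-}^{P'}\ZZ_{\omega(D)}$. Since $\delta(E_D)\ne0$, it follows that $\xi$ is supported in $\Pi\cup I'$, where $I'$ is the set of roots $\al$ of type $a$ with $\pair{\cdot}{\al}=\rho_D+\rho_{D'}$. Both $\xi$ and $I'$ are orthogonal to $\Pi$, so $\xi$ is supported in $I'$. Any $\al,\al'\in I'$ satisfy $\pair{\al'}{\al}=2$ and are therefore equal. Hence $\xi=n\al$ with $n\ge1$, and $\pair{D-\xi}{\al}=1-2n<0$. This contradicts dominance.
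\end{proof}

\subsection{The tangent space}
\begin{theo}\label{theo:tangent}
Let $0\ne\xi\in\NN\Sigma$ and let $J$ be an abelian group.
\begin{enumerate}
\item If $\xi$ is not a loose root, then $T^0_\xi(J)=0$.
\item If $\xi$ is not of the form $\si$ or $\bar\si$ with $\si\in\Sigma$, then $T^1_\xi(J)=0$.
\item For $\si\in\Sigma$ there is an isomorphism $T^1_{\bar\si}(J)\cong J$, natural in $J$.
\item If $\si$ is loose, then $T^0_\si(J)=\{j\in J:2j=0\}$, the group $T^1_\si(J)$ embeds in $J/2J$, and $T^1_\si(\ZZ)=\ZZ/2$.
\end{enumerate}
\end{theo}
\begin{proof}
We first prove (1), (2), (4) and that $T^1_{\bar\si}(J)$ embeds in $J$. We use Proposition \ref{prop:basepoint} throughout. Call $(\beta,q)$ a \emph{pair} if $\xi-q\beta\in\Phi_D\cup\{0\}$. If there is no pair, then $T^1_\xi(J)=0$. If there is only one, then $T^1_\xi(J)$ embeds in $J$. Also $T^0_\xi(J)=0$ unless $\xi\in\Phi_D$. When we study $T^1_\xi$, we may assume $|\xi|\le2$ by Lemma \ref{lem:quadratic}.

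\smallskip
\emph{Case 1: $D$ is of type $a$.} Here $\Phi_D=\emptyset$. A pair exists only if $\xi=q\beta$, and it is then unique. In that case $\xi$ is a multiple of a spherical root $\si\in\{\beta,2\beta\}$. We have $|\si|\ge2$ by (W1), so $\xi=\si$.

\smallskip
From now on $D$ is of type $b$ or $2a$, and $I$ is as in Lemma \ref{lem:table}. We have
\begin{equation}\label{eq:positive}
\pair{\xi}{\al}>0\qquad\text{for all }\al\in I.
\end{equation}
If $\si_D$ exists, let $M$ be its support; all roots in $\Phi_D$ are then supported in $M$. In rows 3--10 write $I=\{\al\}$ and let $\theta$ be the highest root of $M$. The table shows that
\begin{equation}\label{eq:theta}
\bar\si_D=\theta+\al\qquad\text{in rows 3--6, 9 and 10}.
\end{equation}
In rows 7--10, $\si_D$ is the dominant short root of $M$. In rows 7 and 8, $2\si_D-\theta$ equals $2\al_2+\dots+2\al_{n-1}+\al_n$ and $\al_2+2\al_3+2\al_4$ respectively.

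\smallskip
\emph{Case 2: $\xi$ is not supported in $\Delta_D$.} Then $\xi\notin\Phi_D$. There is at most one pair, because $\beta$ must be the only root in the support of $\xi$ outside $\Delta_D$, and $q$ must be its coefficient. Suppose that a pair exists and write $\xi=q\beta+\gamma$. We must show that $\xi\in\Sigma$. By \eqref{eq:positive} we have $\gamma\in\Phi_D$. Since $|\xi|\le2$ and $\beta$ does not move $D$, (W1) gives
\begin{equation}\label{eq:beta}
\pair{\xi}{\beta}\le1,\quad\text{or else $\beta$ is of type $2a$ and }\pair{\xi}{\beta}=2.
\end{equation}

Suppose that $q\ge2$. Then either $\pair{\gamma}{\beta}\le-3$, or $\beta$ is of type $2a$ and $\pair{\gamma}{\beta}\le-2$. In the first case $\beta$ and $\gamma$ are the simple roots of a component $G_2$, so $\gamma\in I$. In the second case $\beta$ is orthogonal to $\Pi$. Either way $\beta$ is adjacent to some $\al\in I$. The component of $\Delta_D$ containing $\al$ is therefore not $G_2$, so $\pair{\gamma}{\al}\le2$. Then $\pair{\xi}{\al}\le2-q\le0$, contrary to \eqref{eq:positive}.

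So $q=1$, and $\xi=\tau+m\si_D$ where $\tau\in\Sigma$ involves $\beta$ and $m\ge0$. Suppose that $m\ge1$. Then $m\si_D\le\gamma$, so we are in rows 7--10, $m=1$, and $\tau=\beta+\gamma-\si_D$.
\begin{itemize}
\item Suppose that $\beta$ is orthogonal to $M$. Then $\gamma$ is orthogonal to $M\cap\Pi$, so $\gamma=\si_D$. Hence $\tau=\beta$ is of type $a$ and $\pair{\xi}{\beta}=2$, contrary to \eqref{eq:beta}.
\item Otherwise we are in row 7 or 9, and $\beta$ is joined to an end node of $M$ by a simple edge. If $\gamma=\si_D$, then $\tau=\beta$ is orthogonal to $\Pi$, so that node is $\al$. Then $\pair{\xi}{\al}=0$, contrary to \eqref{eq:positive}.
\item In the remaining case, $\gamma-\si_D$ is $\al_1$ in row 7, and is $\al_j+\dots+\al_n$ with $2\le j\le n$ in row 9. Then $\tau$ pairs positively with $\al_1^\vee$, respectively $\al_j^\vee$. This is impossible, since that simple root lies in $\Pi$.
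\end{itemize}
Thus $m=0$ and $\xi=\tau\in\Sigma$.

\smallskip
\emph{Case 3: $\xi$ is supported in $\Delta_D$.} Then $\xi=m\si_D$. It is a root only if $m=1$ and we are in rows 7--10. For $T^1_\xi$ we may assume $m\rho_D(\si_D)\le2$. This leaves the following possibilities.
\begin{itemize}
\item Rows 1, 2 with $m=1$. These are covered by Lemma \ref{lem:quadratic}.
\item Rows 3--6 with $m=1$, and rows 9, 10 with $m=2$. By \eqref{eq:theta}, $\xi=\theta+\al$, and $\pair{\theta}{\al}=0$. So $\theta$ is alone in its $\al$-string, and the only pair is $(\al,1)$.
\item Rows 7, 8 with $m=2$. There is no pair, since $\xi-\theta$ has at least two positive coefficients.
\item Rows 7, 8 with $m=1$. The pairs are $(\al_2,1),(\al_1,1)$ in row 7 and $(\al_4,1),(\al_3,1)$ in row 8. As $\xi+\al$ is not a root, the first component of $c_\xi\colon J\to J^2$ is $\pm1$ by \eqref{eq:chev}. So $\ker c_\xi=0$ and $\coker c_\xi\cong J$.
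\item Rows 9, 10 with $m=1$. The only pair is $(\al_n,1)$ in row 9 and $(\al_1,1)$ in row 10. By \eqref{eq:chev}, the map $c_\xi\colon J\to J$ is $\pm2$.
\end{itemize}
For a loose root $\si=\si_D$, (W1) and (W3) give $\rho_{D'}(\si)\le0$ for all $D'\ne D$. So $\si$ does fall under the last item, and $D-\si\in\La^+$. This determines $T^0_\si(J)$. By \eqref{eq:six}, the nonzero group $T^0_\si(\FF_2)$ embeds in $T^1_\si(\ZZ)$. We have proved (1), (2) and (4).

\smallskip
It remains to prove (3). If $T^1_{\bar\si}(\CC)$ were zero, then $T^1_{m\si}(\CC)$ would vanish for all $m\ge1$. By Lemma \ref{lem:lifting} this would contradict Lemma \ref{lem:complex}. Hence $T^1_{\bar\si}(\ZZ)\ne0$ by Lemma \ref{lem:fg}, and this group is infinite cyclic. A generator defines a natural map $J\to T^1_{\bar\si}(J)$. For $J=\ZZ/n$ this map is injective by \eqref{eq:six}, and its target has at most $n$ elements. So it is bijective for all finitely generated $J$. For general $J$ it is surjective by Lemma \ref{lem:fg}. It is injective because $T^1_{\bar\si}$ is left exact, by (1) and \eqref{eq:six}.
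\end{proof}

\section{The integral Cox ring}\label{sec:cox}
We write $\ZZ[s]=\ZZ[s_\si:\si\in\Sigma]$, with $s_\si$ in degree $\si$. Let $\Xi\subset\NN\Sigma$ be a finite set that contains all summands of its elements. We denote by $\ZZ[\Xi]$ the quotient of $\ZZ[s]$ with basis $\{s^\eta:\eta\in\Xi\}$, and similarly over $\CC$.

\subsection{Construction}
\begin{theo}\label{theo:existence}
After rescaling the sections $s_\si$, there is a deformation $\cR$ of $A$ over $\ZZ[s]$ with $\cR\otimes\CC\cong\Cox(W)$ and with the following property. For every $\si\in\Sigma$ and every field $k$, the deformation $(\cR\otimes k)/(s_\tau:\tau\ne\si)$ over $k[s_\si]$ is nontrivial.
\end{theo}
\begin{proof}
\emph{Step 1: the obstruction to integrality.} Let $\Xi\subset\Xi'=\Xi\sqcup\{\xi\}$ be two sets as above. Let $E$ be a deformation over $\ZZ[\Xi]$, and let $F$ be a lifting of $E\otimes\CC$ to $\CC[\Xi']$. The preimage $\tilde E$ of $E$ in $F$ is a lifting of $E$ to the ring $\tilde S=\ZZ[\Xi']+\CC s^\xi$. The quotient
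\[\tilde S/\ZZ s^\xi=\ZZ[\Xi]\oplus(\CC/\ZZ)s^\xi\]
contains $\ZZ[\Xi]$ as a subring. So $E$ has two liftings to it, namely $\tilde E/s^\xi A$ and the base change of $E$. Let $o(E,F)\in T^1_\xi(\CC/\ZZ)$ be their difference. If $o(E,F)=0$, then $\tilde E/s^\xi A$ contains a copy of $E$. Its preimage $E'\subset\tilde E$ is a lifting of $E$ to $\ZZ[\Xi']$ with $E'\otimes\CC=F$.

\smallskip
\emph{Step 2: the axes.} Fix $\si$ and put $\Xi_\si=\{0,\si,\bar\si\}$. By Theorem \ref{theo:tangent}, the deformations over $\CC[\Xi_\si]$ are classified by $T^1_{\bar\si}(\CC)=\CC$. Let $F_z$ be the one with class $z$. The class induced by $\Cox(W)$ is nonzero; otherwise the deformation in Lemma \ref{lem:complex} would be trivial to all orders. By rescaling $s_\si$ we can make this class any nonzero number. We now construct a deformation $E_\si$ over $\ZZ[\Xi_\si]$ that is nontrivial over every field. We then rescale $s_\si$ so that $E_\si\otimes\CC$ is the restriction of $\Cox(W)$.

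If $\si$ is not loose, we take the deformation with class $1\in T^1_\si(\ZZ)=\ZZ$.

If $\si$ is loose, let $E$ be the deformation over $\ZZ[s_\si]/(s_\si^2)$ given by the nonzero element of $T^1_\si(\ZZ)=\ZZ/2$. It has a unique trivialization over any ring in which $2$ is invertible. So each $F_z$ lifts $E\otimes\CC$, and $o(E,F_z)=z+o(E,F_0)$ in $\CC/\ZZ$. The substitution $s_\si\mapsto2s_\si$ makes $E$ trivial and multiplies the obstruction by $4$. Hence $4\,o(E,F_0)=0$. We can therefore choose $z\in\{1,\frac12,\frac14,-\frac14\}$ with $o(E,F_z)=0$. Let $E_\si$ be the lifting of $E$ given by Step 1.

In characteristic $2$, already $E$ is nontrivial, since $T^1_\si(\ZZ)/2$ embeds in $T^1_\si(\FF_2)$ and $\FF_2$ is a direct summand of $k$. Over $\ZZ[\frac12]$ the class of $E_\si$ in $T^1_{2\si}$ is the unit $z$. So $E_\si$ is nontrivial in all other characteristics too.

\smallskip
\emph{Step 3: the other degrees.} Let $\Xi=\bigcup_\si\Xi_\si$. The fibre product of the $E_\si$ over $A$ is a deformation over $\ZZ[\Xi]$, and it is a $\ZZ$-form of the restriction of $\Cox(W)$. We add the remaining elements $\xi\in\NN\Sigma$ to $\Xi$ one at a time, in order of height. Each time $T^1_\xi(\CC/\ZZ)=0$ by Theorem \ref{theo:tangent}, so Step 1 extends the $\ZZ$-form. The process stabilizes in each degree $\la\in\La$ and defines $\cR$.
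\end{proof}

The special treatment of loose roots reflects a familiar phenomenon. For a split quadratic form $Q$ of even rank, the quadric $y^2+Q=1$ becomes a cone modulo $2$, whereas $y^2+y+Q=0$ does not.

\subsection{The universal property}
\begin{theo}\label{theo:universal}
Suppose that $W$ is spherically closed. Let $E$ be a deformation of $A$ over any $\NN\Sigma$-graded ring $S$. There are a unique graded homomorphism $\varphi\colon\ZZ[s]\to S$ and a unique isomorphism of deformations $\cR\otimes_{\ZZ[s],\varphi}S\cong E$.
\end{theo}
\begin{proof}
List the elements of $\NN\Sigma$ as $0=\xi_0,\xi_1,\dots$ in order of height. Let $S^{(n)}$ be the quotient of $S$ by its components of degree $\xi_i$, $i>n$. We prove the statement for $S^{(n)}$ by induction; the case $n=0$ is clear.

Put $\xi=\xi_n$ and lift the homomorphism for $S^{(n-1)}$ to $S^{(n)}$. The base changes of $\cR$ and $E$ are then two liftings of one deformation, and they differ by a class in $T^1_\xi(S_\xi)$. If $\xi\notin\Sigma$, the lifted homomorphism is unique and the class is zero. If $\xi=\si\in\Sigma$, we may add any $j\in S_\si$ to $\varphi(s_\si)$. This changes the class in $T^1_\si(S_\si)=S_\si$ by $j$, because $E_\si$ has class $1$. So exactly one choice makes the class vanish. In both cases the isomorphism lifts uniquely, as $T^0_\xi(S_\xi)=0$.
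\end{proof}

For $S=R[s]$ the deformations are Rees algebras of filtered $R$-algebras with associated graded ring $A\otimes R$. The theorem classifies them by the $R$-points of the affine space $\mathbb{A}^\Sigma$, for every ring $R$.

\begin{ex}
Let $H$ be split, semisimple and simply connected. Let $G=H\times H$ and let $W$ be the wonderful compactification of $H_{\mathrm{ad}}$, which is spherically closed. By \cite[\S4]{CJ}, the Rees algebra of the canonical filtration on $\ZZ[H]$ is a deformation of $A$ over $\ZZ[s]$. So it is obtained from $\cR$ by a substitution $s_\si\mapsto n_\si s_\si$. If a prime $p$ divided some $n_\si$, then $H_{\FF_p}$ would carry a nontrivial action of $\Gm$ commuting with $H\times H$, which is impossible. Hence all $n_\si=\pm1$, and $\Spec\cR$ is the Vinberg monoid over $\ZZ$.
\end{ex}

\section{Integral models of spherical varieties}\label{sec:models}
We now prove Theorem \ref{theo:main}. We may assume that $G=G_{\mathrm{sc}}\times Z$ with $G_{\mathrm{sc}}$ simply connected and $Z$ a split torus. Indeed, the kernel of a central isogeny is diagonalizable, so it acts trivially on a $\ZZ$-form of $\CC[X]$ if it acts trivially on $\CC[X]$.

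\subsection{The associated wonderful variety}\label{subsec:assoc}
Let $G_\CC/H$ be the open orbit of $X$; its weight lattice is $\ZZ\Gamma$. We have
\[\cV=\{v:v(\si)\le0\text{ for all }\si\in\Sigma\}\]
for a linearly independent set $\Sigma$, whose elements we take to be primitive in $\ZZ\Gamma\cap\ZZ\Delta$. The group $N(H)/H$ acts on $B$-eigenfunctions and thereby embeds in $\Hom(\ZZ\Gamma,\CC^\times)$. By a theorem of Knop, its annihilator lies in $\ZZ\Delta$ and has a basis of multiples of the elements of $\Sigma$. So $\Hom(\ZZ\Gamma/\ZZ\Sigma,\CC^\times)=\hat H/H$ for a subgroup $\hat H\subset N(H)$. The weight lattice of $G_\CC/\hat H$ is $\ZZ\Sigma$. Hence this space has a wonderful compactification $W$ with spherical roots $\Sigma$, on which the centre acts trivially. See \cite{Kn}, \cite[\S6]{Lu} or \cite[\S30]{Ti}.

We apply the previous sections to $W$ and then adjoin the characters of $Z$. That is, we replace $\La$ and $\La^+$ by their direct sums with $X^*(Z)$, and we tensor $A$ and $\cR$ with $\ZZ[Z]$.

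Trivialize the line bundles at the base point of $G_\CC/\hat H$ so that all $s_\si$ take the value $1$. Sections then become functions on $G_\CC$, and we get an equivariant homomorphism
\begin{equation}\label{eq:eval}
(\cR\otimes\CC)/(s_\si-1:\si\in\Sigma)\longrightarrow\CC[G].
\end{equation}
It sends $f_D$ to an equation of the preimage of $D$. A $B$-eigenfunction in $\CC[X]\subset\CC[G]$ is also an $\hat H$-eigenfunction. So, up to a scalar, it is the image of $f_\la$ for a unique $\la\in\La^+$. In this way we regard $\Gamma$ as a submonoid of $\La^+$, with $\ZZ\Sigma\subset\ZZ\Gamma$ and with $\omega$ injective on $\ZZ\Gamma$.

Let $v_1,\dots,v_m\in\cV$ be the valuations of the $G$-stable prime divisors of $X$. By normality,
\begin{equation}\label{eq:Gamma}
\Gamma=\{\la\in\ZZ\Gamma\cap\La^+:v_i(\la)\ge0\text{ for all }i\}.
\end{equation}
Call $P\subset\La^+$ \emph{downward closed} if $(P-\NN\Sigma)\cap\La^+\subset P$. Since $v_i(\si)\le0$, the monoid $\Gamma$ is downward closed. It also contains an element $\la_0$ with $\rho_D(\la_0)>0$ for all $D$. To see this, take a $B$-eigenfunction on $X$ that vanishes on the preimages of all colors.

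\subsection{Filtered algebras}
In this subsection $\Gamma$ may be any finitely generated submonoid of $\La^+$ that is saturated in $\ZZ\Gamma$.

\begin{defi}
An $R$-algebra $E$ with $G$-action is \emph{of type $\Gamma$} if it has an exhaustive multiplicative $\NN$-filtration by $G$-stable $R$-submodules such that $\gr E\cong A(\Gamma)\otimes R$, with $\nabla(\la)$ in degree $\hgt(\la)$.
\end{defi}

The weight $\omega(\la)$ does not occur in lower steps of the filtration. So $f_\la$ has a unique lift of the same weight in the same step, which we also denote by $f_\la$. These lifts are $U$-invariant and multiplicative.

\begin{lem}\label{lem:type}
Let $E$ be an $R$-algebra of type $\Gamma$.
\begin{enumerate}
\item The algebra $E$ is finitely generated, and $E^U=\bigoplus_{\la\in\Gamma}Rf_\la$.
\item It is finite over any $G$-stable $R$-subalgebra that contains all $f_\la$.
\item If $R$ is a polynomial ring over an algebraically closed field, then $E$ is a normal domain.
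\item Let $R=\fo$ be a discrete valuation ring. If $E'\subset E[1/\pi]$ is also of type $\Gamma$ and $(E')^U=E^U$, then $E'=E$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds for $\gr E$ by \S\ref{subsec:A}, hence for $E$.

For (2), note that the $G$-submodule generated by $f_\la$ generates the corresponding line bundle on $G/B^-$. So $\bigoplus_n\nabla(n\la)$ is finite over the subring generated by that submodule. Applying this to generators of $\Gamma$ proves the statement for the associated graded rings, and (2) follows. Compare \cite{Gr}.

For (3), the ring $\gr E$ is the degree zero part of $R[\Gamma]\otimes\ZZ[G]^U$ for a grading by $X^*(T)$. It is therefore a noetherian normal domain, and $E$ is normal by \cite[Lemma 4.15]{CJ}.

In (4), both algebras are integral over $E\cap E'$ by (2). The ring $E/\pi E$ is reduced, so $E$ is integrally closed in $E[1/\pi]$. Hence $E'\subset E$. In each algebra, the $n$-th step of the filtration is the largest $G$-submodule whose weights have height at most $n$. So the inclusion induces a map $\gr E'\to\gr E$. It matches the highest weight vectors, hence is bijective by \eqref{eq:frob}.
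\end{proof}

For each $\la\in\La^+$, lift a weight basis of $\nabla(\la)$ to a set $\bfB[\la]\subset\cR_\la$ of weight vectors. Together these sets form a $\ZZ[s]$-basis of $\cR$. For a ring homomorphism $a\colon\ZZ[s]\to R$ and a downward closed set $P$, put
\[\bfO_a(P)=\bigoplus_{\la\in P}R\,\bfB[\la]\ \subset\ \cR\otimes_{\ZZ[s],a}R.\]
This is the $R$-span of the images of the $\cR_\la$, $\la\in P$. So it is $G$-stable and independent of the choices. If $\la\in P$ and $P\setminus\{\la\}$ is also downward closed, then $\bfO_a(P)/\bfO_a(P\setminus\{\la\})=\nabla(\la)\otimes R$. If $\Gamma$ is downward closed, then $\bfO_a(\Gamma)$ is an algebra of type $\Gamma$. We omit $a$ from the notation when $R=\ZZ$ and $a(s_\si)=1$ for all $\si$.

\subsection{The model and its fibres}
We return to the weight monoid $\Gamma$ of $X$ and define $\bfO=\bfO(\Gamma)$.

\begin{proof}[Proof of Theorem \ref{theo:main}(1) and (2)]
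The map \eqref{eq:eval} sends the highest weight vectors of $\bfO\otimes\CC$ to those of $\CC[X]$, so it identifies the two algebras. Part (1) follows from the previous subsection. By Lemma \ref{lem:type}, $\bfO\otimes k$ is a finitely generated normal domain whose $U$-invariants are multiplicity free, with weights $\Gamma$. So its spectrum is spherical with weight monoid $\Gamma$.

Let $k$ have positive characteristic. We use the following facts \cite{HH}: strong $F$-regularity is an open condition, it passes to direct summands, and a local ring is Gorenstein and strongly $F$-regular if its quotient by a nonzerodivisor is.

We claim that $A\otimes k$ is Gorenstein and strongly $F$-regular; the torus $Z$ can be ignored here. The ring $k[G]^U$ is strongly $F$-regular \cite{Ha}, and $A\otimes k$ is a direct summand of a polynomial ring over it. So $A\otimes k$ is strongly $F$-regular, and in particular Cohen--Macaulay. The ring $A\otimes\CC$ is Cohen--Macaulay too \cite{KR}. Hence the factorial ring $\Cox(W)$ is Cohen--Macaulay and therefore Gorenstein, and so is $A\otimes\CC$. By Stanley's theorem \cite{St}, whether a graded Cohen--Macaulay domain is Gorenstein depends only on its Hilbert series. This proves the claim.

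Now take $R=k[t_1,\dots,t_m]$ and $a(s_\si)=\prod_it_i^{-v_i(\si)}$, and let $E=\bfO_a(\La^+)$. Then $\gr E=A\otimes R$ is Gorenstein and strongly $F$-regular. The Rees algebra of $E$ has both properties along its special fibre, hence everywhere, as it is $\NN$-graded. So $E$ is strongly $F$-regular.

Let $v=(v_1,\dots,v_m)$. Giving $t^n\bfB[\la]$ the degree $(\la,n)$ defines a grading of $E$ by the group
\[(\La\oplus\ZZ^m)/\{(\la,v(\la)):\la\in\ZZ\Gamma\}.\]
By \eqref{eq:Gamma}, the degree zero part is spanned by the $t^{v(\la)}\bfB[\la]$ with $\la\in\Gamma$. Setting all $t_i=1$ identifies it with $\bfO\otimes k$. So $\bfO\otimes k$ is a direct summand of $E$.
\end{proof}

\subsection{Nondegeneracy}
A nontrivial deformation of $A$ might a priori become trivial on the subalgebra of type $\Gamma$. We show that this does not happen on the coordinate axes.

\begin{prop}\label{prop:nondegenerate}
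Let $k$ be algebraically closed and let $\si\in\Sigma$. Define $a\colon\ZZ[s]\to k$ by $a(s_\si)=1$ and $a(s_\tau)=0$ for $\tau\ne\si$. Then the algebra $E=\bfO_a(\Gamma)$ is not equivariantly isomorphic to $A(\Gamma)\otimes k$.
\end{prop}
\begin{proof}
Suppose that it is. Then $E=\bigoplus_{\la\in\Gamma}N_\la$ is graded, with $f_\la\in N_\la\cong\nabla(\la)\otimes k$. Let $\cS=(\cR\otimes k)/(s_\tau:\tau\ne\si)$, an algebra of type $\La^+$ over $k[s_\si]$. We will show that the deformation $\cS$ is trivial, contrary to Theorem \ref{theo:existence}.

\smallskip
\emph{Step 1.} Let $u\in\Hom(\ZZ\Gamma,\ZZ)$ satisfy $u(\si)\ge0$, and let $\fo=k[t]_{(t)}$. Inside $E\otimes_kk(t)$, the $\fo$-spans of the $t^{u(\la)}N_\la$ and of the $t^{u(\la)}\bfB[\la]$ are algebras of type $\Gamma$ with the same $U$-invariants. They coincide by Lemma \ref{lem:type}(4). So if an element of $N_\la$ involves $\bfB[\mu]$, then $u(\mu)\le u(\la)$ for all such $u$. This means that $\la-\mu\in\QQ_{\ge0}\si$. Also $\la-\mu\in\ZZ\Gamma\cap\ZZ\Delta$, so $\la-\mu\in\NN\si$ by the choice of $\Sigma$.

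Hence $N_\la$ lies in the image of the injection $\cS_\la\to E$, and we regard it as a submodule of $\cS_\la$. Counting dimensions gives
\[\cS_\la=\bigoplus_{n\ge0}s_\si^nN_{\la-n\si}\qquad(\la\in\Gamma),\]
where $N_\mu=0$ for $\mu\notin\Gamma$. We say that the $n$-th summand has \emph{order} $n$. The order is a $G$-stable grading of the ring $\bigoplus_{\la\in\Gamma}\cS_\la$.

\smallskip
\emph{Step 2.} Let $\la_0$ be as in \S\ref{subsec:assoc}, and let $\cC$ be the degree zero part of $\cS[1/f_{\la_0}]$. Its elements are fractions with numerator in some $\cS_{n\la_0}$. So the order makes $\cC$ an $\NN$-graded domain. We have $\cS[1/f_{\la_0}]=\bigoplus_{\la\in\La}\cC f_\la$, and we extend the order by giving every $f_\la$ order $0$. Then $s_\si$ has order $1$, because $s_\si f_{n\la_0-\si}$ does for large $n$.

For $g\in G(k)$, the element $gf_{\la_0}/f_{\la_0}$ has order $0$. Up to a scalar it is a product of positive powers of all the elements $gf_D/f_D\in\cC$. Hence each $gf_D$ has order $0$. The subalgebra generated by $s_\si$ and all $gf_\la$, $\la\in\La^+$, is therefore graded by order. By Lemma \ref{lem:type}(2) and (3), its integral closure in $\cS[1/f_{\la_0}]$ is $\cS$. So $\cS$ is graded by order.

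\smallskip
\emph{Step 3.} Let $y\in\cS_\mu$ have order $n$. Choose $\nu\in\La^+$ with $\mu+\nu\in\NN\la_0$. Then $(gy)(gf_\nu)=g(yf_\nu)$ has order $n$, and so does $gy$. Thus $G$ preserves the order on $\cS$, and on $\cS/s_\si\cS=A\otimes k$. All $U$-invariants of $A\otimes k$ have order $0$, so the whole of $A\otimes k$ has order $0$. The order zero part of $\cS$ therefore maps isomorphically onto $A\otimes k$, and the deformation $\cS$ is trivial.
\end{proof}

\subsection{Models over a discrete valuation ring}
We use the notation of Theorem \ref{theo:main}(3), and we let $k=\fo/\pi$. The symbol $\le$ denotes the usual dominance order on weights.

\begin{lem}\label{lem:good}
Let $E$ be a good model. There is $w\in\Hom(\ZZ\Gamma,\ZZ)$ with the following property. For a finite set $P\subset\Gamma$ that is closed downwards in $(\Gamma,\le)$, put $E(P)=E\cap(\bfO(P)\otimes K)$. If $\la$ is maximal in $P$, then
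\[E(P)/E(P\setminus\{\la\})=\pi^{-w(\la)}\nabla(\la)\otimes\fo\quad\text{inside }\nabla(\la)\otimes K.\]
In particular, $E$ is of type $\Gamma$ and $E^U=\bigoplus_\la\pi^{-w(\la)}\fo f_\la$.
\end{lem}
\begin{proof}
Since $E$ and $E/\pi E$ are noetherian domains, the $\pi$-adic order is a valuation on $E[1/\pi]$. Let $w(\la)$ be its value on $f_\la$. The elements $f'_\la=\pi^{-w(\la)}f_\la$ have nonzero reductions. By hypothesis these reductions form a basis of $(E/\pi E)^U$.

We use induction on $|P|$. Let $N$ be the quotient in the statement. Both $N$ and $E/E(P)$ are torsion free. So $E(P)/\pi$ embeds in $E/\pi$, and the sequence
\[0\to E(P\setminus\{\la\})/\pi\to E(P)/\pi\to N/\pi\to0\]
is exact. Its first term has a good filtration, so the sequence remains exact on $U$-invariants \cite[II.2.13, II.4.13]{Ja}. The invariants of the middle term have as basis the $f'_\mu$ with $\mu\in P$. Hence $(N/\pi)^U$ is the line spanned by $f'_\la$.

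It follows that the weight space of $N$ of weight $\la$ is $\fo f'_\la$. By \eqref{eq:frob} we get $N\subset\pi^{-w(\la)}\nabla(\la)\otimes\fo$. Modulo $\pi$ this inclusion of lattices is injective on $U$-invariants, hence injective. So it is an equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(3)]
For an integral $w\in\cV$, put $E_w=\bigoplus_{\la\in\Gamma}\pi^{-w(\la)}\fo\,\bfB[\la]$. This is a $G$-stable subalgebra, isomorphic to $\bfO_a(\Gamma)$ with $a(s_\si)=\pi^{-w(\si)}$. By Lemma \ref{lem:type} it is a good model. By Lemmas \ref{lem:good} and \ref{lem:type}(4), a good model is determined by its invariant $w$. It remains to show that this invariant always lies in $\cV$.

Suppose that $E$ is a good model with $w\notin\cV$. Let $h$ be a rational coweight that is positive on all simple roots. As $\Sigma$ is linearly independent, we may choose $h$ so that $\max_{\tau\in\Sigma}w(\tau)/h(\tau)$ equals $1$ and is attained at a single root $\si$. Adjoining a root of $\pi$ multiplies $w$ and $h$ by an integer and does not change the special fibre. So we may assume that $h$ is integral.

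Consider the algebra
\[E'=\sum_{\la\in\Gamma}\pi^{h(\la)}E(\{\mu\in\Gamma:\mu\le\la\}).\]
By Lemma \ref{lem:good} it is of type $\Gamma$, with invariant $w-h$. Its special fibre is $A(\Gamma)\otimes k$, because $h(\mu)<h(\la)$ whenever $\mu<\la$. On the other hand $w-h\in\cV$, so $E'=E_{w-h}$. The special fibre of $E_{w-h}$ is $\bfO_a(\Gamma)$ with $a(s_\si)=1$ and $a(s_\tau)=0$ for $\tau\ne\si$. Over the algebraic closure of $k$ this contradicts Proposition \ref{prop:nondegenerate}.
\end{proof}

\begin{cor}\label{cor:unique}
Any finitely generated $G$-stable $\ZZ$-form $\bfO'$ of $\bfO\otimes\QQ$ that has the properties in Theorem \ref{theo:main} is equivariantly isomorphic to $\bfO$.
\end{cor}
\begin{proof}
Let $w_p\in\cV$ be the invariant of the good model $\bfO'\otimes\ZZ_{(p)}$. It vanishes for almost all $p$, by finite generation. Exchanging the two forms gives $-w_p\in\cV$, so $w_p$ vanishes on $\Sigma$. The algebra $\bfO$ is graded by $\ZZ\Gamma/\ZZ\Sigma$. Hence the character $\prod_pp^{-w_p}$ of this group defines an equivariant automorphism of $\bfO\otimes\QQ$. It carries $\bfO$ onto $\bfO'$, since it does so at every prime.
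\end{proof}

\begin{cor}\label{cor:projective}
Let $X$ be a projective spherical $G_\CC$-variety and let $L$ be an ample $G_\CC$-linearized line bundle. Then $X$ has a flat projective model $\Proj\bigoplus_n\bfO_n$ over $\ZZ$, where each $\bfO_n$ is a $\ZZ$-form of $H^0(X,L^n)$ filtered by dual Weyl modules. Its geometric fibres are spherical, and those of positive characteristic are globally $F$-regular.
\end{cor}
\begin{proof}
Apply Theorem \ref{theo:main} to the affine spherical $(G\times\Gm)_\CC$-variety $\Spec\bigoplus_nH^0(X,L^n)$. A projective variety with a strongly $F$-regular section ring is globally $F$-regular \cite{Sm}.
\end{proof}

\end{document}
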